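\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{df}[thm]{\bf Definition}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{ex}[thm]{\bf Example}

\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\hk}{\widehat{\kappa}}
\newcommand{\pr}[2]{\langle #1,#2^\vee\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\Inv}{{\rm Inv}}
\newcommand{\inv}{{\rm inv}}
\newcommand{\odd}{{\rm odd}}
\newcommand{\sgn}{{\rm sgn}}
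\newcommand{\wt}{{\rm wt}}

\numberwithin{equation}{section}

\begin{document}
\title[A cancellation-free Blattner formula]
{Demazure atoms and a cancellation-free Blattner formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a cancellation-free formula for the $K$-multiplicities of the
discrete series of every connected linear semisimple Lie group. The
partition function in Blattner's formula is shown to be a
multiplicity-free sum of Demazure atoms for the complexified group, which
is a flagged Cauchy identity. Each atom then contributes a finite set of
piecewise linear paths, and the multiplicity of a $K$-type is the number
of paths with a given end point.
\end{abstract}
\maketitle

\section{Introduction}

Let $G_\R$ be a connected linear semisimple Lie group with a compact
Cartan subgroup, and let $K$ be the complexification of a maximal compact
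subgroup. Blattner's formula, proved by Hecht and Schmid \cite{HS}, gives
the multiplicity of the $K$-type $V_\mu$ in the discrete series
representation $\pi_\lambda$ with Harish-Chandra parameter $\lambda$;
\begin{equation*}
m_\lambda(\mu)=\sum_{v\in W_K}\sgn(v)\,
p\bigl(v(\mu+\rho_c)-\lambda-\rho_n\bigr).
\end{equation*}
Here $p$ counts the partitions of a weight into positive noncompact
roots, and $\rho_c$, $\rho_n$ are the half sums of the positive compact
and noncompact roots. Because of the signs, the formula does not even tell
whether $V_\mu$ occurs until the whole sum has been computed (see the
discussions in \cite{BV,HSY}). Kostant's multiplicity formula has the same
defect, and there it is removed by tableaux, crystals and Littelmann paths
\cite{Li}. It is natural to ask for a set of combinatorial objects whose
cardinality is $m_\lambda(\mu)$.

For the holomorphic discrete series, which are generalized Verma modules,
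such a set is provided by Schmid's theorem \cite{Sc} and the
Littlewood-Richardson rule (cf.\ \cite{Er}). In general, Paradan \cite{Pa}
expressed $m_\lambda(\mu)$ as an index on a reduced space, and Hochs, Song
and Yu \cite{HSY} extended this to tempered representations. Baldoni and
Vergne \cite{BV} gave an algorithm for the alternating sum in the case of
$U(p,q)$, and Willenbring and Zuckerman \cite{WZ} studied its positivity
through a generating function. As far as we know, a counting formula valid
for all discrete series has not been found.

Our aim is to give one. Our first step resembles an idea of Kwon \cite{Kw}. He regards
the Cauchy kernel $\prod(1-x_iy_j)^{-1}$, which is a priori a character of
a Levi subalgebra, as an object for the larger Lie algebra obtained by
adding the missing simple root. The Demazure crystals of the larger algebra
then yield flagged Cauchy identities. The Cauchy kernel is the generating
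function of $p$ for the holomorphic discrete series of $U(p,q)$, and the
missing root is the noncompact simple root. For an arbitrary discrete
series, we expand the generating function of $p$ by means of the Demazure
operators of the complexification $G$ of $G_\R$, rather than those of $K$.
We obtain
\begin{equation}\label{intro-cauchy}
\prod_{\alpha\in\Phi_n^+}\frac{1}{1-e^\alpha}=\sum_{\tau\in\Gamma}\hk_\tau,
\end{equation}
where $\Phi_n^+$ is the set of positive noncompact roots, $\hk_\tau$ is a
Demazure atom for $G$, and $\Gamma$ is an explicit set of weights (Theorem
\ref{cauchy}).

A single monomial on the left of \eqref{intro-cauchy} may contribute
negatively to Blattner's formula, but we show that an atom never does. Its
contribution is a sum over paths, which begin near $\lambda$ and change
direction by reflections and Cayley transforms according to local rules.
This gives our main result (Theorem \ref{main});
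\begin{equation*}
m_\lambda(\mu)=\#\{\,\text{paths of shape $(\lambda,\tau)$, $\tau\in\Gamma$,
with weight $\mu+2\rho_c$}\,\}.
\end{equation*}
The statement and the proof are uniform, so that the exceptional groups are
included. The paths are defined in terms of the root system and the finite
set of $K$-orbits on the flag variety.

The proof borrows several known techniques. Our rule for reflections is
modeled on the Lakshmibai-Seshadri paths \cite{Li} and the alcove paths of
Lenart and Postnikov \cite{LP}. Deforming a continuous parameter to zero
and recording the walls is the method of \cite{ALTV}, whose Hodge theoretic
form is due to Davis and Vilonen \cite{DV1,DV2}. The invariant that we
deform is a version of the twisted motivic Chern class of Koncki and Weber
\cite{KW} (cf.\ \cite{BSY}), and the rank one identities for it are
analogues of those of Lusztig and Vogan \cite{LV}.

Section 2 collects the facts that we need on Demazure characters and
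$K$-orbits. Section 3 contains the proof of \eqref{intro-cauchy}. In
Section 4 we attach a character to each point of a parameter space and find
how it changes across walls. The paths are defined in Section 5, where the
main result is proved.

\section{Preliminaries}

\subsection{Blattner's formula}
Let $G$ be a simply connected semisimple complex group,
$\theta={\rm Ad}(z)$ an inner involution, and $K=G^\theta$, which is
connected. Let $G_\R$ be the real form with Cartan involution $\theta$.
Every connected linear semisimple group with discrete series is a quotient
of such a $G_\R$ by a finite central subgroup, so it suffices to consider
these groups.

Fix a maximal torus $T\subset K$ of $G$. Let $\Phi$ be the root system of
$G$, $P$ the weight lattice, $W$ the Weyl group, and $(\ ,\ )$ a
$W$-invariant inner product on $E=P\otimes\R$. Let $\Phi^+$ be any positive
system, with simple roots $\alpha_i$, simple reflections $s_i$ and half sum
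$\rho$. It is the union of the set $\Phi_c^+$ of positive roots of $K$ and
its complement $\Phi_n^+$. We denote by $W_K$ the Weyl group and by $R(K)$
the representation ring of $K$. Let $\cD:\Z[P]\to R(K)$ be the linear map
given by Weyl's formula
\[
\cD(e^\mu)=\frac{\sum_{v\in W_K}\sgn(v)e^{v(\mu+\rho_c)}}
{\sum_{v\in W_K}\sgn(v)e^{v\rho_c}}.
\]
For each strictly dominant $\lambda\in P$ there is a discrete series
representation $\pi_\lambda$, and all of them are obtained as $\Phi^+$ and
$\lambda$ vary. Blattner's formula \cite{HS} can be written as
\begin{equation}\label{blattner}
\pi_\lambda|_K=\cD\Bigl(e^{\lambda+\rho-2\rho_c}
\prod_{\alpha\in\Phi_n^+}(1-e^\alpha)^{-1}\Bigr).
\end{equation}

\subsection{Demazure characters}
Put $D_if=(f-e^{-\alpha_i}s_if)/(1-e^{-\alpha_i})$ for $f\in\Z[P]$, and
$D_\bi=D_{i_1}\cdots D_{i_l}$ for a word $\bi=(i_1,\ldots,i_l)$. For
$\tau\in P$, write $\tau=w_\tau\tau^+$ with $\tau^+$ dominant and $w_\tau$
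of minimal length. If $\bi$ is a reduced word for $w_\tau$, then the {\it
Demazure character} and the {\it Demazure atom} are
\[
\kappa_\tau=D_\bi\, e^{\tau^+},\qquad
\hk_\tau=(D_{i_1}-1)\cdots(D_{i_l}-1)\,e^{\tau^+}.
\]
Each is the sum of $e^\tau$ and terms which are higher in the dominance
order. Let $\{f,g\}$ be the constant term of
$fg\prod_{\alpha\in\Phi^+}(1-e^\alpha)$. The next lemma is well known
(cf.\ \cite{vdK}).

\begin{lem}\label{dual}
For $\tau,\upsilon\in P$, we have
$\{\hk_\tau,\kappa_\upsilon\}=\delta_{\tau,-\upsilon}$.
\end{lem}
\pf The operators $D_i$ are self-adjoint, and $D_i\kappa_\upsilon$ is
$\kappa_{s_i\upsilon}$ if $(\upsilon,\alpha_i)>0$ and $\kappa_\upsilon$
otherwise. By induction on the length of $w_\tau$, we may therefore assume
that $\tau$ is dominant. If $\{e^\tau,\kappa_\upsilon\}\neq0$, then
$w\rho-\rho-\tau$ is a weight of $\kappa_\upsilon$ for some $w\in W$. Hence
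$|\upsilon|\geq|\tau+\rho-w\rho|\geq|\tau|$, where the last inequality is
strict unless $w=1$. By self-adjointness the same argument gives
$|\tau|\geq|\upsilon|$. So the pairing is the coefficient in
$\kappa_\upsilon$ of the antidominant extremal weight $-\tau$, which is
$\delta_{\tau,-\upsilon}$. \qed

\subsection{Orbits on the flag variety}
We refer to \cite{RS,Vo} for the facts recalled here. Let $\cB$ be the flag
variety of $G$. A {\it frame} is a $\theta$-stable maximal torus $H$
together with an $H$-fixed point $b\in\cB$. We identify the character group
of $H$ with $P$ so that the tangent weights at $b$ are $\Phi^+$. The set $X$
of $K$-conjugacy classes of frames is finite, and $(H,b)\mapsto Kb$ is a
bijection from $X$ to $K\backslash\cB$. The stabilizer of $b$ in $K$ is the
semidirect product of $H^\theta$ and a unipotent group. Let $x_0$ be the
frame given by $T$ and $\Phi^+$.

For $x\in X$, the involution $\theta$ acts on $P$ by an element
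$\theta_x\in W$, and the character group of $H^\theta$ is
\[
P_x=P/(1-\theta_x)P.
\]
A root $\alpha$ is {\it real} if $\theta_x\alpha=-\alpha$, {\it imaginary}
if $\theta_x\alpha=\alpha$, and {\it complex} otherwise. An imaginary root
is {\it compact} or {\it noncompact} according as $\theta$ is $1$ or $-1$
on its root space. The set $\Phi_x$ of real roots spans the
$(-1)$-eigenspace of $\theta_x$.

Composing the identification of characters with $w\in W$ gives a frame
$w\times x$ with the same torus. Let $G_\alpha\simeq SL_2$ be the subgroup
attached to a root $\alpha$. If $\alpha$ is noncompact imaginary, then
conjugation by a Cayley element of $G_\alpha$ gives a frame $c_\alpha x$
with involution $s_\alpha\theta_x$. The tori of $x$ and $c_\alpha x$ have
the subgroup $\ker\alpha$ in common. For $\xi\in P_x$ and
$\xi'\in P_{c_\alpha x}$, we write $\xi\equiv_\alpha\xi'$ if they agree on
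$(\ker\alpha)^\theta$, that is, if they are congruent modulo
$(1-\theta_x)P+\Z\alpha$. The set $X$ with all these operations has a purely
combinatorial description \cite{AC}.

Given a frame, a Weyl chamber $A\subset E$ determines an $H$-fixed point
$b_A$, whose tangent weights are the $A$-positive roots. Put $O_A=Kb_A$,
and let $\cL_A(\nu)$ be the $G$-equivariant line bundle with weight $\nu$
at $b_A$. We omit $A$ when it is the dominant chamber. Let $\alpha$ be
$A$-simple, and let $\ell=G_\alpha b_A$ be the projective line through
$b_A$ and $b_{s_\alpha A}$. The $K$-orbits meet $\ell$ as follows.
\begin{itemize}
\item[(R1)] If $\alpha$ is complex, they meet it in one point and its
complement. The point is $b_A$ if $\theta_x\alpha$ is $A$-positive, and
$b_{s_\alpha A}$ otherwise.
\item[(R2)] If $\alpha$ is compact imaginary, then $\ell\subset O_A$.
\item[(R3)] If $\alpha$ is noncompact imaginary, then the orbit $O_A$ of
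the frame $c_\alpha x$ meets $\ell$ in the complement of
$\{b_A,b_{s_\alpha A}\}$. The group $G_\alpha^\theta\simeq\C^\times$ is
transitive on this complement, with stabilizer generated by
$\alpha^\vee(-1)$. The two points are in one orbit if and only if
$s_\alpha\times x=x$, if and only if $\alpha\neq0$ in $P_{c_\alpha x}$.
\item[(R4)] If $\alpha$ is real, then $x=c_\alpha x'$ for some $x'$, and
the only other solution is $s_\alpha\times x'$. So (R3) applies to $x'$.
\end{itemize}

\subsection{Galleries}
For chambers $A,A'$, let $\Inv(A,A')$ be the set of roots which are
$A'$-positive and $A$-negative. Let $Z(x;A,A')$ be the variety of pairs
$(b,b')$ in the $G$-orbit of $(b_A,b_{A'})$ with $b\in O_A$. It is a bundle
of affine spaces over $O_A$. Hence its $K$-equivariant line bundles
correspond to the elements of $P_x$, by taking the fiber at $(b_A,b_{A'})$.

A minimal gallery from $A$ to $A'$ gives a Bott-Samelson resolution of the
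closure of $G(b_A,b_{A'})$ (cf.\ \cite{BK}). Its points are sequences
$(b_0,\ldots,b_l)$ in which consecutive terms lie on a line of prescribed
type. The divisors $\{b_{j-1}=b_j\}$ have normal crossings, and we denote
them by $\partial_\gamma$, where $\gamma\in\Inv(A,A')$ is the root of the
$j$th wall. With $\boxtimes$ referring to $b_0$ and $b_l$, we have
equivariantly
\begin{equation}\label{BS}
\cL_A(-\nu)\boxtimes\cL_{A'}(\nu)\simeq
\cO\Bigl(\sum_{\gamma\in\Inv(A,A')}\pr{\nu}{\gamma}\,\partial_\gamma\Bigr).
\end{equation}

\begin{lem}\label{regular}
Let $\nu\in P$ satisfy $\theta_x\nu=-\nu$, and suppose that
$(\nu,\delta)\geq0$ whenever $\delta$ is $A$-positive and $\theta_x\delta$
is $A$-negative. Then $\cL_A(2\nu)$ has a $K$-invariant section on
$\overline{O_A}$ which vanishes nowhere on $O_A$.
\end{lem}
\pf Put $A'=\theta_xA$. By \eqref{BS}, the invariant section of
$\cL_A(\nu)\boxtimes\cL_{A'}(-\nu)$ on $G(b_A,b_{A'})$ extends to the
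resolution, and hence to the closure, which is normal. We have
$\cL_{A'}(-\nu)=\cL_A(\nu)$ and $zb_A=b_{A'}$. So we may pull the section
back by $b\mapsto(b,zb)$. \qed

\section{A flagged Cauchy identity}

In this section we expand the generating function of $p$ in Demazure atoms.
The coefficients turn out to be dimensions of spaces of invariant sections
on varieties with a dense orbit.

\subsection{Lattices attached to words}
To a word $\bi$ we attach a frame $x_\bi$ and a lattice
$\Lambda_\bi\subset P$. The empty word gives $(x_0,0)$. If a word gives
$(x,\Lambda)$, then the word obtained by appending $i$ on the right gives
\begin{equation}\label{lattice}
\begin{cases}
(s_i\times x,\ s_i\Lambda), &\text{if $\alpha_i$ is complex and
$\theta_x\alpha_i\in\Phi^+$},\\
(c_{\alpha_i}x,\ \Lambda+\Z\alpha_i), &\text{if $\alpha_i$ is noncompact
imaginary},\\
(x,\ \{\nu\in\Lambda\,|\,\langle\nu,\alpha_i^\vee\rangle\in2\Z\}),
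&\text{if $\alpha_i$ is real},\\
(x,\ \Lambda), &\text{otherwise}.
\end{cases}
\end{equation}

\begin{prop}\label{invariants}
Let $\nu\in P$ be dominant. The multiplicity of the trivial representation
in $\cD(D_\bi e^\nu)$ is $1$ if $\nu\in\Lambda_\bi$, and $0$ otherwise.
\end{prop}
\pf \textsc{Step 1}. Let $S$ be the stabilizer in $K$ of the point $b$ of
a frame $x$. A subgroup of finite index in $S$ is determined by the lattice
$\Lambda$ of the weights which are trivial on it, and we denote it by
$S_\Lambda$. Note that $\theta_x=-1$ on $\Lambda$. Let $Y(x,\Lambda)$ be a
smooth projective $K$-variety over $\cB$ with dense orbit $K/S_\Lambda$. We
claim that $\Lambda_\bi$ is a lattice of this kind for $x_\bi$, and that
\begin{equation}\label{euler}
\chi\bigl(Y(x_\bi,\Lambda_\bi),\cL(\nu)\bigr)=\cD(D_\bi e^\nu)
\qquad(\nu\in P).
\end{equation}
For the empty word this is the Borel-Weil-Bott theorem. Suppose that it
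holds for $Y=Y(x,\Lambda)$, and let $(x',\Lambda')$ be given by
\eqref{lattice}. Let $Y'$ be the variety of pairs $(y,b')$ such that $b'$
is on the line of type $i$ through the image of $y\in Y$. We map $Y'$ to
$\cB$ by $b'$. Since $Y'$ is a $\mathbb{P}^1$-bundle over $Y$, we have
$\chi(Y',\cL(\nu))=\cD(D_\bi D_ie^\nu)$.

By \cite[Theorem 7.1]{Ko}, a surjective morphism $f$ of smooth projective
varieties, whose general fiber is a point or $\mathbb{P}^1$, satisfies
$Rf_*\cO=\cO$. So it is enough to find an equivariant rational map
$Y'\dashrightarrow K/S_{\Lambda'}$ over $\cB$ whose general fiber is a
point or an irreducible rational curve. Let $\ell$ be the line of type $i$
through $b$.

In the first two cases of \eqref{lattice}, $S_\Lambda$ has a dense orbit on
$\ell$ by (R1) and (R3). This orbit contains the point of the frame $x'$,
whose stabilizer has the lattice $s_i\Lambda$ and $\Lambda+\Z\alpha_i$,
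respectively. Hence $K/S_{\Lambda'}$ is dense in $Y'$.

In the other cases, let $S_\ell$ be the stabilizer of $\ell$ in $K$ and
$S_\ell^\circ$ its identity component. Then $S_\ell/S=\ell\cap Kb$ is
$\mathbb{P}^1$, $\C$ or $\C^\times$. The fibers of
$K/S_\Lambda\to K/S_\ell^\circ S_\Lambda$ are connected unramified covers
of this curve, so they are rational. Base change by $K/S\to K/S_\ell$ gives
a rational map from $Y'$ to $K/(S_\ell^\circ\cap S)S_\Lambda$ with the same
fibers. If $\alpha_i$ is not real, the curve is simply connected, so
$S_\ell^\circ\cap S$ is connected and lies in $S_\Lambda$. If $\alpha_i$ is
real, then by (R3) the component group of $S_\ell^\circ\cap S$ is generated
by $\alpha_i^\vee(-1)$. Thus $(S_\ell^\circ\cap S)S_\Lambda=S_{\Lambda'}$,
and the claim follows.

\textsc{Step 2}. Let $Y=Y(x_\bi,\Lambda_\bi)$, and let $L$ be the pull-back
of $\cL(\nu)$, which is nef. We show that $H^j(Y,L)^K=0$ for $j>0$. Consider
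the Kirwan-Ness stratification of $Y$ for $M=L^n\otimes L_1$, where $L_1$
is an ample equivariant line bundle. An unstable stratum has a one-parameter
subgroup $\beta$ and a $\beta$-fixed center. By Teleman's theorem
\cite[Section 2]{Te}, we have $H^*(Y,L)^K=H^*(Y^{ss},L)^K$ provided that,
on each center, the $\beta$-weight of $L$ is zero or has the same sign as
that of $M$.

Each component of a center is open in one of the finitely many components
$F$ of fixed loci of subtori of $T$. Let $a_0,a_1$ be the weights on $L|_F$
and $L_1|_F$ of the largest subtorus fixing $F$ pointwise. Then $\beta$ is
a positive multiple of $na_0+a_1$, and the condition reads
$(a_0,na_0+a_1)\geq0$. It holds for large $n$. Since $Y$ has a dense orbit,
$Y^{ss}$ is empty or has a point as its quotient. So $Y^{ss}$ is affine,
which gives the vanishing.

\textsc{Step 3}. The space of invariant sections of $L$ on the dense orbit
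is a line if $\nu\in\Lambda_\bi$, and zero otherwise. In the first case the
square of such a section extends to $Y$ by Lemma \ref{regular}, and hence
so does the section. Now apply \eqref{euler}. \qed

\subsection{The identity}
By Proposition \ref{invariants}, the dominant weights in $\Lambda_\bi$ are
the same for all reduced words $\bi$ of a given element of $W$. We put
\begin{equation}
\Gamma=\{\,\tau\in P\,|\,(-\tau)^+\in\Lambda_\bi
\text{ for a reduced word $\bi$ of $w_{-\tau}$}\,\}.
\end{equation}

\begin{thm}\label{cauchy}
Every $\tau\in\Gamma$ is a sum of positive roots, and
\[
\prod_{\alpha\in\Phi_n^+}\frac1{1-e^\alpha}=\sum_{\tau\in\Gamma}\hk_\tau .
\]
\end{thm}
\pf By triangularity, the left-hand side is $\sum n_\tau\hk_\tau$ for unique
integers $n_\tau$, where $\tau$ runs over the sums of positive roots. By
Lemma \ref{dual}, $n_\tau$ is, for every $\tau\in P$, the constant term of
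$\kappa_{-\tau}\prod_{\alpha\in\Phi_c^+}(1-e^\alpha)$. By the denominator
formula for $K$, this is the multiplicity of the trivial representation in
$\cD(\kappa_{-\tau})$. It remains to use Proposition \ref{invariants}. \qed

\begin{ex}\label{C2}{\rm
Let $G=Sp_4$ and $P=\Z^2$, with $\alpha_1=(1,-1)$ and $\alpha_2=(0,2)$.

(1) If $\alpha_1$ is noncompact and $\alpha_2$ is compact, then
$G_\R=Sp(1,1)$ and $\Gamma=\{\,(k,\pm k)\,|\,k\geq0\,\}$.

(2) If both are noncompact, then $G_\R=Sp(4,\R)$ and $\pi_\lambda$ is not
holomorphic. The lattices of the words $1$, $12$, $121$ are $\Z(1,-1)$,
$\Z(1,1)$ and the root lattice. Those of $2$, $21$, $212$, $2121$ are
$\Z(0,2)$, $\Z(2,0)$, $2P$, $2P$. Hence
\[
\Gamma=\{\,(2a,2b)\,|\,a,b\geq0\,\}\cup
\{\,(a,-b)\,|\,a\geq b\geq0,\ a-b\in2\Z\,\}.
\]}
\end{ex}

\section{Twisted characters and wall crossing}

In this section we place the characters $\cD(e^{\lambda+\rho-2\rho_c}\hk_\tau)$
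in a family with a continuous parameter. We need an extra variable $q$,
because one of our identities will be divided by a power of $q$ before we
put $q=0$.

\subsection{Twisted characters}
Let $Y$ be a smooth projective $K$-variety and $N$ an equivariant
$\Q$-line bundle on $Y$. Let $Z$ be a smooth quasi-projective $K$-variety
of dimension $d$ over $Y$. A {\it twisted line bundle} on $Z$ is an
equivariant line bundle $L$ with a nowhere vanishing invariant section $s$
of $(N\otimes L^{-1})^m$ for some $m\geq1$. On a subvariety $F$ which is
contracted in $Y$, it defines a local system of finite order, whose
cohomology we denote by $H^*(F,L)$.

Choose a smooth projective equivariant compactification $\overline Z$ over
$Y$, whose boundary $\Delta=\sum\Delta_j$ has simple normal crossings.
Extend $L$ to $\overline Z$ and write $\frac1m{\rm div}(s)=\sum a_j\Delta_j$.
The line bundle $\fl N=L(\sum\fl{a_j}\Delta_j)$ does not depend on the
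extension. We put
\begin{equation}\label{defC}
C(Z,L)=\sum_{r=0}^d(-q)^r\,
\chi\bigl(\overline Z,\Omega^{d-r}(\log\Delta)\otimes\fl N\bigr)\in R(K)[q].
\end{equation}
When $K$ and $Y$ are trivial, an affine space of dimension $d$ has
$C=(-q)^d$. For $\mathbb{P}^1$ with three points removed, we have $C=1$ if
$\deg\fl N=-1$, and $C=q$ if $\deg\fl N=-2$.

\begin{prop}\label{hodge}\mbox{}
\begin{itemize}
\item[(1)] $C(Z,L)$ does not depend on $\overline Z$.
\item[(2)] $(-1)^{\dim Z}C(Z,L)$ is additive for stratifications of $Z$
into smooth $K$-stable subvarieties.
\item[(3)] Let $Z\to Z'$ be an equivariant fiber bundle over $Y$ with
smooth base and fiber $F$. If $H^*(F,L)=0$, then $C(Z,L)=0$. If the spaces
$H^*(F,L)$ are one-dimensional and form a twisted line bundle $L'$ on $Z'$,
then $C(Z,L)=C(F,L)\,C(Z',L')$, where $C(F,L)$ is non-equivariant. If $F$
is finite and the direct image of $L$ is the sum of twisted line bundles
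$L'_i$, then $C(Z,L)=\sum C(Z',L'_i)$.
\end{itemize}
\end{prop}
\pf This is a standard consequence of the theory of mixed Hodge modules
\cite{Sa} (see \cite{BSY} for the untwisted case, and \cite{Ta,DV1} for
equivariant and twisted modules). We use two facts from \cite{Sa}. The
graded de Rham functor commutes with proper direct images. For the direct
image of a variation of Hodge structure across a normal crossing divisor,
this functor is computed by the logarithmic de Rham complex of the Deligne
extension with residues in $[0,1)$.

Let $\widetilde Y\to Y$ be the $\C^\times$-bundle of $N^m$, on which we let
$\C^\times$ act through the $m$th power. On $Z\times_Y\widetilde Y$, the
section $s$ makes $L$ a $(K\times\C^\times)$-equivariant flat bundle of
finite order. It is a summand of the complexification of a variation of
type $(0,0)$, and its Deligne extension is the pull-back of $\fl N$. Let
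$M$ be its direct image on $\widetilde Y$, twisted by $(d)[2d]$. Apply the
graded de Rham functor, descend to $Y$, and take Euler characteristics,
recording ${\rm Gr}_F^j$ by $q^{-j}$. By the two facts, the result is
$(1-q^{-1})(-1)^dC(Z,L)$, where the first factor comes from the fibers of
$\widetilde Y\to Y$. So $(-1)^dC(Z,L)$ is an additive function of the class
of $M$ in the Grothendieck group. This proves (1). The Gysin triangle gives
(2), and (3) follows by taking the direct image to $Z'$ first. \qed

\subsection{States}
A {\it state} is a triple $\sigma=(x,\xi,\nu)$, where $x\in X$,
$\xi\in P_x$, and $\nu\in E$ is regular. For $v\in E$ we write
$\bar v=\frac12(v+\theta_xv)$, which also makes sense for $\xi$. We call
$\nu$ the {\it direction} of $\sigma$, and
\[
\eta=\eta(\sigma)=\bar\xi-\bar\nu
\]
its {\it position}. From now on, a root $\delta$ is called {\it positive}
(for $\sigma$) if $(\nu,\delta)>0$. We denote by $A_\nu$ the chamber of
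$\nu$, and by $\rho_\sigma$ the half sum of the positive real roots. A
positive real root $\delta$ is called {\it even} or {\it odd} for $\sigma$
according to the parity of
\begin{equation}\label{parity}
\pr{\xi+\rho_\sigma}{\delta}+\fl{\pr{\nu}{\delta}}.
\end{equation}
For a set $J$ of positive real roots, let $\odd(J)$ be the number of its
odd elements and $\Sigma J$ the sum of its elements. Note that $2\delta=0$
in $P_x$ for every real root $\delta$.

The position is orthogonal to all real roots. We say that $\sigma$ is {\it
singular} if it is orthogonal to some other root. For a non-singular state,
let $A_\sigma$ be the chamber of $\eta+\varepsilon\nu$, where
$\varepsilon>0$ is small. A chamber is called {\it standard} for $x$ if its
closure contains a $\theta_x$-fixed vector orthogonal only to real roots.
Thus $A_\sigma$ is standard.

Let $\nu$ be rational and let $A$ be any chamber. On $Z=Z(x;A,A_\nu)$, the
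line bundle $L$ corresponding to $\xi$ is twisted with respect to
$N=\cL_A(\eta)\boxtimes\cL_{A_\nu}(\nu)$, since $\eta+\nu$ and $\xi$ agree
on the Lie algebra of $H^\theta$. We define
\[
C_A(\sigma)=C_A(x,\xi,\nu)=C(Z,L).
\]
By construction, $C_{wA}(w\times x,w\xi,w\nu)=C_A(x,\xi,\nu)$ for $w\in W$.
In the rest of this section all directions are rational.

\subsection{Change of chamber}

\begin{lem}\label{rankone}
Let $\alpha$ be a positive root which is $A$-simple and orthogonal to
$\eta$. Put $A^-=s_\alpha A$ and $n=\pr{\nu}{\alpha}$.
\begin{itemize}
\item[(1)] Let $\alpha$ be complex and $n\notin\Z$. Then $C_{A^-}(\sigma)$
is $qC_A(\sigma)$ if $\theta_x\alpha$ is $A$-positive, and $C_A(\sigma)$
otherwise.
\item[(2)] Let $\alpha$ be real and $n\notin\Z$. Then
$C_{A^-}(\sigma)=q^eC_A(x,\xi+\alpha,\nu)$, where $e=1$ if
$\pr{\xi}{\alpha}\equiv\fl n\pmod 2$, and $e=0$ otherwise.
\item[(3)] If $\alpha$ is compact imaginary, then
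$C_{A^-}(\sigma)=-qC_A(\sigma)$.
\item[(4)] If $\alpha$ is noncompact imaginary, then
\[
C_{A^-}(\sigma)=\sum_{\xi'\equiv_\alpha\xi}C_A(c_\alpha x,\xi',\nu)-C_A(\sigma).
\]
\end{itemize}
\end{lem}
\pf For $(b,b'')\in Z(x;A^-,A_\nu)$, there is a unique point $b'\neq b$ on
the line $\ell$ of type $\alpha$ through $b$ such that $(b',b'')$ is in the
$G$-orbit of $(b_A,b_{A_\nu})$. Since $(\eta,\alpha)=0$, the bundle $N$ is
pulled back from the variety $Y$ of pairs $(\ell,b'')$. We stratify by the
$K$-orbit of $b'$, and apply Proposition \ref{hodge} to the map
$(b,b'')\mapsto(b',b'')$. Its fiber is $F=(\ell\cap O_{A^-})\setminus\{b'\}$.
By \eqref{BS}, $s^{1/m}$ has order $n$ at $b=b'$. So for $n\notin\Z$ the
strata with $F\simeq\C^\times$ contribute nothing.

(1) We use (R1). If $\theta_x\alpha$ is $A$-negative, the map is an
isomorphism onto $Z(x;A,A_\nu)$. Otherwise only the stratum $b'\in O_A$
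contributes. It has codimension one and $F\simeq\C$, which gives the factor
$(-1)(-q)$.

(2) Only the open stratum contributes, and there $F$ is $\ell$ with three
points removed. Choose a coordinate $u$ on $\ell$ such that
$\ell\cap O_A=\C^\times$, and an integer $j\equiv\pr{\xi}{\alpha}\pmod 2$.
By (R3) and the invariance under $G_\alpha^\theta$, the section $s^{1/m}$
is $(u-u(b'))^nu^{(j-n)/2}$ in a trivialization of $L$ on $\C^\times$. Hence
\[
\deg\fl N=\fl n+\fl{(j-n)/2}+\fl{(-j-n)/2},
\]
which is $-2$ for $j=\fl n$ and $-1$ for $j=\fl n+1$. So $C(F,L)=q^e$, and
$H^*(F,L)=H^1(F,L)$ is a line. To find its character, let $b'=b_A$ and
$h\in H^\theta$. If $\alpha(h)=1$, then $h$ is trivial on $\ell$ and acts
on $H^1(F,L)$ by $\xi(h)$. If $\alpha(h)=-1$, then $b_{A^-}$ is its only
fixed point in $F$, and it acts by $-\xi(h)$ by the Lefschetz formula. So
the character is $\xi+\alpha$.

(3) By (R2), there is one stratum, and $F\simeq\C$.

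(4) By (R3), the closed stratum is isomorphic to $Z(x;A,A_\nu)$ and has
codimension one. The open stratum is a cover of $Z(c_\alpha x;A,A_\nu)$ of
degree one or two. The direct image of $L$ corresponds to the representation
induced from the restriction of $\xi$ to $(\ker\alpha)^\theta$, which is
the sum of the characters $\xi'\equiv_\alpha\xi$. \qed

\begin{cor}\label{real}
Let $\sigma$ be non-singular. Suppose that the positive roots separating
$A$ from $A_\sigma$ form a set $J$ of real roots, and that
$\pr{\nu}{\delta}\notin\Z$ for $\delta\in J$. Then
\[
C_A(x,\xi+\Sigma J,\nu)=q^{\odd(J)}C_{A_\sigma}(\sigma).
\]
\end{cor}
\pf Apply Lemma \ref{rankone} (2) along a minimal gallery from $A_\sigma$
to $A$. Suppose that the roots in $J'$ have been crossed, and $\delta$ is
the next one. Then $\delta$ is simple for the positive system of $\Phi_x$
with half sum $\rho_\sigma-\Sigma J'$. So
$\pr{\xi+\Sigma J'}{\delta}=\pr{\xi+\rho_\sigma}{\delta}-1$, and $e=1$ if
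and only if $\delta$ is odd. \qed\vskip 3mm

A {\it general point} of a rational affine hyperplane $\Pi\subset E$ will
mean a rational point of $\Pi$ outside a suitable locally finite union of
other hyperplanes. Let $\sigma$ be singular, where $\nu$ is a general point
of a hyperplane $\{\,\nu\,|\,(\bar\xi-\bar\nu,\delta_0)=0\,\}$ which does
not contain $0$. Let $\Psi$ be the set of roots orthogonal to $\eta$. The
vectors $\bar\delta$ ($\delta\in\Psi$) are proportional, so $\Psi$ contains
at most one positive imaginary root. The other positive roots have
$\pr{\nu}{\delta}\notin\Z$. For $u\in\R$, let $A(u)$ be the chamber of
\[
\eta+\varepsilon(\nu-\bar\nu+u\bar\nu)\qquad(\text{$\varepsilon>0$ small}),
\]
when this vector is regular. We use the limiting chambers $A(\pm\infty)$
and $A(0^\pm)$. The chambers $A(0^+)$ and $A(0^-)$ are separated only by
the imaginary root in $\Psi$, and coincide if there is none. We put
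\begin{equation}\label{defI}
I(\sigma)=\{\,\delta\in\Psi\,|\,(\nu,\delta)>0>(\nu-\bar\nu,\delta)\,\}.
\end{equation}
This set consists of one root from each pair $\{\delta,\theta_x\delta\}$ of
positive complex roots in $\Psi$.

\begin{cor}\label{complex}
We have $C_{A(-\infty)}(\sigma)=C_{A(0^-)}(\sigma)$ and
$C_{A(0^+)}(\sigma)=q^{|I(\sigma)|}C_{A(+\infty)}(\sigma)$.
\end{cor}
\pf The complex roots $\delta\in\Psi$ with $(\bar\nu,\delta)>0$ come in
pairs $\{\delta_1,\delta_2\}$, where $\delta_2=\theta_x\delta_1$ and
$(\nu-\bar\nu,\delta_1)>0$. We apply Lemma \ref{rankone} (1). A minimal
gallery from $A(-\infty)$ to $A(0^-)$ crosses the roots $\delta_1$. They
are positive for $\sigma$, and $\delta_2$ is negative on the chambers of the
gallery, so there is no factor. A minimal gallery from $A(0^+)$ to
$A(+\infty)$ crosses the roots $\delta_2$, while $\delta_1$ is positive on
its chambers. If $\delta_2$ is positive for $\sigma$, that is, if
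$\delta_2\in I(\sigma)$, we get a factor $q$. If not, we use
$\alpha=-\delta_2$ and get no factor. \qed

\subsection{Change of direction}

\begin{lem}\label{walls}
Let $A$ be standard for $x$. Let $\nu_0$ be a general point of a rational
hyperplane $\Pi$, let it be regular, and let $\nu$ be close to $\nu_0$. Put
$R=C_A(x,\xi,\nu_0)-C_A(x,\xi,\nu)$.
\begin{itemize}
\item[(1)] We have $R=0$, unless $\Pi$ is given by $\pr{\,\cdot\,}{\gamma}=k$
with $k\in\Z_{>0}$ and $\gamma\in\Phi_x\cup\Inv(A,A_\nu)$.
\item[(2)] Suppose that $\gamma\in\Inv(A,A_\nu)$ is not real. Then $R=0$
for $\pr{\nu}{\gamma}>k$, and
\[
R=(1-q)\,q^{(l-l'-1)/2}\,C_A(x,\xi-k\gamma,s_\gamma\nu_0)
\]
for $\pr{\nu}{\gamma}<k$, where $l=|\Inv(A,A_\nu)|$ and
$l'=|\Inv(A,s_\gamma A_\nu)|<l$.
\item[(3)] Suppose that $\gamma$ is real and $A$-simple. Then $R=0$ for
$\pr{\nu}{\gamma}>k$, and
\[
R=(1-q)\sum C_A(x',\xi',\nu_0)
\]
for $\pr{\nu}{\gamma}<k$, where the sum is over the pairs $(x',\xi')$ with
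$c_\gamma x'=x$, $\xi'\equiv_\gamma\xi$ and $\pr{\xi'}{\gamma}=k$.
\end{itemize}
\end{lem}
\pf Since $A$ is standard, $\Phi_x$ is the Levi root system of a
$\theta$-stable parabolic subgroup $Q$ fixing $b_A$. The closure
$\overline{O_A}$ is the inverse image of a closed $K$-orbit in $G/Q$, and
is smooth. Take an equivariant log resolution of its boundary which is an
isomorphism over the orbits of codimension at most one. Let $\overline Z$
be the Bott-Samelson bundle over this resolution. Its boundary consists of
the divisors $\partial_\delta$, and of those coming from the base, which we
call {\it orbit divisors}. We extend $L$ by pull-back from the base. By
\eqref{BS}, the coefficient $a_j$ of $\partial_\delta$ is
$\pr{\nu}{\delta}$. The coefficients of the orbit divisors are those for
$\cL_A(\eta+\nu)$, so they are affine functions of $\nu-\bar\nu$.

Let $\mathcal{J}$ be the set of $j$ with $a_j(\nu_0)\in\Z$ and
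$a_j(\nu)<a_j(\nu_0)$. Passing from $\nu_0$ to $\nu$ twists $\fl N$ by
$\cO(-\sum_{j\in\mathcal{J}}\Delta_j)$. For $U\subset\mathcal{J}$, let
$\Delta_U$ be the set of points which lie on $\Delta_j$ exactly for
$j\in U$. The restriction of the bundle $\fl N$ for $\nu_0$ to $\Delta_U$
is a twisted line bundle. By inclusion-exclusion and the residue sequence
for $\Omega^1(\log\Delta)$,
\begin{equation}\label{jump}
R=\sum_{\emptyset\neq U\subset\mathcal{J}}
(-1)^{|U|-1}(1-q)^{|U|}\,C(\Delta_U,\fl N).
\end{equation}

\textsc{Case 1}. Suppose that we are in the situation of (2). A nonconstant
function of $\nu-\bar\nu$ is not constant on $\Pi$. So $\mathcal{J}$ is
empty for $\pr{\nu}{\gamma}>k$, and consists of $\partial_\gamma$ for
$\pr{\nu}{\gamma}<k$. In the latter case $\Delta_U$ is the variety of
sequences of flags attached to the gallery of length $l-1$ from $A$ to
$s_\gamma A_\nu$, which is obtained by folding at the wall of $\gamma$. The
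weight of $\fl N$ at the $H$-fixed sequence is $\xi-k\gamma$. Every root
$\delta$ crossed by the folded gallery differs from $\pm\gamma$, so
$\pr{s_\gamma\nu_0}{\delta}\notin\Z$.

Suppose that the gallery is not minimal, and consider the first step which
crosses a wall for the second time. The part before it is minimal. Without
changing the variety, we may replace this part by a minimal gallery whose
last step crosses the same wall. We then have three consecutive flags
$b\neq b'\neq b''$ on a line, and we forget $b'$. Over $b\neq b''$ the fiber
is $\C^\times$ with nontrivial monodromy, and over the divisor $b=b''$ it
is $\C$. By Proposition \ref{hodge}, we may delete the two steps at the
cost of a factor $q$. Repeating this, we obtain (2).

\textsc{Case 2}. In the situations of (1) and (3), $\mathcal{J}$ contains
only orbit divisors. We stratify $\Delta_U$ into smooth fiber bundles over
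the varieties $Z(x';A,A_\nu)$, where $x'$ runs over the frames whose orbit
$O'$ for the chamber $A$ lies in $\overline{O_A}\setminus O_A$. For such a
frame, $\theta_{x'}=w\theta_x$ with an involution $w\neq1$ in the Weyl group
of $\Phi_x$. A cocharacter $y$ with $wy=-y$ lies in $K$, and acts on the
fiber over $(b_A,b_{A_\nu})$. The monodromy along its orbits is
$\exp(\pm2\pi i\langle\nu_0,y\rangle)$. If this is not $1$, then the
cohomology of the fiber vanishes by the K\"unneth formula.

So $x'$ contributes only if $\langle\nu_0,y\rangle\in\Z$ for all such $y$.
As $\nu_0$ is general, this forces $w$ to be a reflection $s_\gamma$ with
$\gamma\in\Phi_x$, and $\Pi$ to be given by $\pr{\,\cdot\,}{\gamma}=k\in\Z$.
This proves (1).

Let $\gamma$ be $A$-simple. Then $\theta_{x'}=s_\gamma\theta_x$ sends all
the other $A$-positive roots of $\Phi_x$ to $A$-negative roots. Hence $O'$
has codimension one and $c_\gamma x'=x$. Conversely, each $x'$ with
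$c_\gamma x'=x$ gives an orbit of codimension one. Restricting to the line
in (R3), we see that its coefficient is
$\frac12(\pr{\nu}{\gamma}+j)$ for an integer
$j\equiv\pr{\xi}{\gamma}\pmod2$. So it belongs to $\mathcal{J}$ exactly
when $\pr{\nu}{\gamma}<k$ and $k\equiv\pr{\xi}{\gamma}\pmod2$. This
congruence is also the condition for $\xi'$ as in (3) to exist, and then
$\xi'$ is unique. It is the character of $\fl N$ at the point $b_A$ of
$x'$, because $(\ker\gamma)^\theta$ acts trivially on the line and
$\gamma^\vee$ has weight $k$ on $N$. Now (3) follows from \eqref{jump}. \qed

\section{Paths and the Blattner formula}

\subsection{Paths}
For a state $\sigma=(x,\xi,\nu)$ and $t>0$, put $t\sigma=(x,\xi,t\nu)$. We
call $\sigma$ {\it generic} if no nonzero rational linear form vanishes on
$\nu$. In this subsection all states are generic, and we write
$\sigma^\pm=(1\pm\varepsilon)\sigma$ with $\varepsilon>0$ small. An {\it
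inversion} of $\sigma$ is a root $\delta$ with $(\nu,\delta)>0>(\eta,\delta)$,
and $\inv(\sigma)$ is the number of inversions.

Let $\gamma$ be a positive noncompact imaginary root for
$\sigma=(x,\xi,\nu)$ with $\pr{\xi}{\gamma}=\pr{\nu}{\gamma}$, and put
\[
I=\{\,\delta\in\Phi_{c_\gamma x}\,|\,
(\nu,\delta)>0>(\nu,\delta+s_\gamma\delta)\,\}.
\]
This is the set \eqref{defI}. If $\xi'\equiv_\gamma\xi+\Sigma I$, we say
that $\sigma$ and $\sigma_c=(c_\gamma x,\xi',\nu)$ form a {\it Cayley pair}
$(\sigma,\sigma_c)$.

\begin{df}\label{moves}{\rm
A {\it move} is one of the following.
\begin{itemize}
\item[(1)] An {\it ascent} $\sigma\to\sigma_c$, where $(\sigma,\sigma_c)$
is a Cayley pair and all roots in $I$ are even for $\sigma_c$.
\item[(2)] A {\it descent} $\sigma_c\to\sigma$, where $(\sigma,\sigma_c)$
is a Cayley pair and all roots in $I$ are odd for $\sigma_c$.
\item[(3)] A {\it fold}
$\sigma=(x,\xi,\nu)\to\sigma'=(x,\xi-k\gamma+\Sigma J,s_\gamma\nu)$. Here
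$\gamma$ is an inversion of $\sigma^+$ with $k=\pr{\nu}{\gamma}\in\Z$, other
than a compact imaginary root orthogonal to $\eta$, and
\[
J=\{\,\delta\in\Phi_x\,|\,(s_\gamma\nu,\delta)>0>(\nu,\delta)\,\}.
\]
We require that $\inv(\sigma^+)=\inv(\sigma'^{\,-})+|J|+1$ and that all
roots in $J$ are even for $\sigma'$.
\end{itemize}}
\end{df}

We say that $\sigma$ is {\it blocked} if $\eta$ is orthogonal to a root
$\delta$ such that both $\delta$ and $\theta_x\delta$ are positive. We say
that $\sigma$ is {\it final} if
\begin{itemize}
\item[(F1)] $(\bar\xi,\delta)>0$ for every positive root $\delta$ which is
not real,
\item[(F2)] the positive real roots $\delta$ are mutually orthogonal, and
all $\pr{\xi}{\delta}$ are even.
\end{itemize}
The vector $\bar\xi$ is a weight of the Lie algebra of $H^\theta\subset K$,
and we denote by $\wt(\sigma)$ its $K$-conjugate which is a
$\Phi_c^+$-dominant weight of $T$. Explicitly, if $\sigma$ is final, then
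$x$ is obtained from some $w\times x_0$ by Cayley transforms, and
$\wt(\sigma)$ is the dominant element of $W_Kw^{-1}\bar\xi$.

\begin{df}{\rm
A {\it path} from $\sigma_0$ is a sequence of states
$\sigma_0,\ldots,\sigma_r$ ($r\geq0$) with numbers
$1=t_0>t_1>\cdots>t_r>t_{r+1}=0$ such that
\begin{itemize}
\item[(1)] $t_j\sigma_{j-1}\to t_j\sigma_j$ is a move for $1\leq j\leq r$,
\item[(2)] $t\sigma_j$ is not blocked for $t_j>t>t_{j+1}$ and $0\leq j\leq r$,
\item[(3)] $\sigma_r$ is final.
\end{itemize}
Its {\it weight} is $\wt(\sigma_r)$.}
\end{df}

Moves do not change the position. So as $t$ decreases from $1$ to $0$, the
points $\eta(t\sigma_j)$ trace a continuous piecewise linear curve, which
ends at the vector $\bar\xi$ of $\sigma_r$.

Let $\cA$ be the $W$-stable arrangement of the hyperplanes
$\langle\,\cdot\,,\delta_1^\vee+\delta_2^\vee\rangle=k$, where
$\delta_1,\delta_2\in\Phi$, $\delta_1\neq-\delta_2$ and $k\in\Z$. A state
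which is singular or admits a move has its direction on a hyperplane of
$\cA$. Hence there are finitely many paths from a given state. A generic
direction lies on at most one hyperplane of $\cA$, and this hyperplane does
not contain $0$.

\subsection{The recursion}
Fix $x$ and $\xi$. On a region of $\cA$ the chamber $A_\sigma$ is constant.
By Lemma \ref{walls} (1), $C_{A_\sigma}(\sigma)$ has one and the same value
at all rational points of the region outside a locally finite union of
hyperplanes. For any state $\sigma$ with direction in this region, let
$\cF(\sigma)\in R(K)$ be this value at $q=0$.

\begin{prop}\label{recursion}
For a generic state $\sigma$, we have
\[
\cF(\sigma^+)=\epsilon\,\cF(\sigma^-)+\sum_{\sigma\to\sigma'}\cF(\sigma'^{\,-}),
\]
where the sum is over all moves, $\epsilon=0$ if $\sigma$ is blocked, and
$\epsilon=1$ otherwise.
\end{prop}
\pf We may assume that $\nu$ lies on a hyperplane $\Pi$ of $\cA$. Both sides
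and the conditions defining the moves depend only on the face of $\cA$
containing $\nu$. So we replace $\nu$ by a general point of this face.

\textsc{Case 1}. Suppose that $\sigma$ is not singular, and put
$A=A_\sigma$. Then $\sigma$ is not blocked and has no ascent. By Lemma
\ref{walls} (1), we may assume that $\Pi$ is given by
$\pr{\,\cdot\,}{\gamma}=k\in\Z_{>0}$, where $\gamma$ is an inversion or a
real root.

Let $\gamma$ be an inversion, and let $\sigma'$ and $J$ be as in Definition
\ref{moves} (3). The chambers $A$ and $A_{\sigma'}$ are separated by $J$.
By Lemma \ref{walls} (2) and Corollary \ref{real},
\[
C_A(\sigma^+)-C_A(\sigma^-)=(1-q)\,q^{(l-l'-1)/2+\odd(J)}\,
C_{A_{\sigma'}}(\sigma'),
\]
where $l=\inv(\sigma)$ and $l'=\inv(\sigma')+|J|$. The exponent is zero
exactly when $\sigma\to\sigma'$ is a fold. By Lemma \ref{walls} (1), the
last factor has constant term $\cF(\sigma'^{\,-})$.

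Let $\gamma$ be real, and put
$I=\{\,\delta\in\Phi_x\,|\,(\nu,\delta)>0>(\nu,\delta+s_\gamma\delta)\,\}$.
Let $B$ be the chamber of
$\eta+\varepsilon(\nu+s_\gamma\nu)+\varepsilon^2\gamma$. It is standard,
it is separated from $A$ by $I$, and $\gamma$ is $B$-simple. By Corollary
\ref{real} and Lemma \ref{walls} (3),
\[
q^{\odd(I)}\bigl(C_A(\sigma^+)-C_A(\sigma^-)\bigr)
=(1-q)\sum_{\sigma'}C_B(\sigma'),
\]
where the sum is over the Cayley pairs $(\sigma',\sigma)$. Each $\sigma'$ is
singular, with $\Psi=\Phi_x$, $I(\sigma')=I$, $A(0^+)=B$ and
$A(+\infty)=A_{\sigma'^{\,-}}$. So by Corollary \ref{complex} and Lemma
\ref{walls} (1), $C_B(\sigma')$ is $q^{|I|}$ times a polynomial with
constant term $\cF(\sigma'^{\,-})$. We divide by $q^{\odd(I)}$ and put
$q=0$. What remains on the right is the sum over the descents.

\textsc{Case 2}. Suppose that $\sigma$ is singular. There is no descent, and
$A_{\sigma^\pm}=A(\mp\infty)$. By Lemma \ref{walls} (1) and (2),
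$\cF(\sigma^\pm)$ is the constant term of $C_{A(\mp\infty)}(\sigma)$. We use
Corollary \ref{complex}.

If $\Psi$ has no imaginary root, then there is no move, and
$C_{A(-\infty)}(\sigma)=q^{|I(\sigma)|}C_{A(+\infty)}(\sigma)$. This is the
assertion, since $\sigma$ is blocked if and only if $I(\sigma)\neq\emptyset$.

Otherwise let $\gamma$ be the positive imaginary root in $\Psi$, and put
$k=\pr{\nu}{\gamma}=\pr{\xi}{\gamma}$. The state is blocked. If $\gamma$ is
compact, then there is no move, and $\cF(\sigma^+)=0$ by Lemma
\ref{rankone} (3).

Let $\gamma$ be noncompact, and put $B=A(0^+)$ and $I=I(\sigma)$. Then
$\Psi=\Phi_{c_\gamma x}$, and $B$ is standard for $c_\gamma x$. By Lemma
\ref{rankone} (4),
\[
C_{A(-\infty)}(\sigma)=\sum_{\xi'\equiv_\gamma\xi}C_B(c_\gamma x,\xi',\nu)-C_B(\sigma).
\]
We apply Lemma \ref{walls} (3) to each term of the sum. By (R3) and (R4),
there are either one character $\xi'$ and two frames, or two characters and
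one frame. In both cases we obtain
\[
C_{A(-\infty)}(\sigma)=\sum_{\xi'\equiv_\gamma\xi}
C_B\bigl(c_\gamma x,\xi',(1-\varepsilon)\nu\bigr)
+(1-q)\,C_B(s_\gamma\times x,\xi,\nu)-q\,C_B(\sigma).
\]
By Corollary \ref{real}, the first sum gives at $q=0$ the sum over the
ascents. The reflection $s_\gamma$ carries $(s_\gamma\times x,\xi,\nu)$ to
$\sigma'=(x,\xi-k\gamma,s_\gamma\nu)$. So by Corollary \ref{complex}, the
second term gives $\cF(\sigma'^{\,-})$ if $I=\emptyset$, and $0$ otherwise.

It remains to see that $I=\emptyset$ is the condition for a fold. We have
$J=\emptyset$, since $\gamma$ is orthogonal to $\Phi_x$. The difference
$\inv(\sigma^+)-\inv(\sigma'^{\,-})$ is the sum of the signs of
$(\delta,\gamma)$ over the roots $\delta\in\Psi$ which are positive for
$\sigma$. The root $\gamma$ contributes $1$, a positive complex pair
$\{\delta,\theta_x\delta\}$ contributes $\pm2$ with the sign of
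$(\bar\nu,\delta)>0$, and a positive complex pair
$\{\delta,-\theta_x\delta\}$ contributes $0$. So the difference is $1+2|I|$,
as required. \qed

\begin{prop}\label{end}
Let $\sigma$ be generic and $t>0$ small. If $\sigma$ is final and
$\mu=\wt(\sigma)-2\rho_c$ is dominant for $K$, then $\cF(t\sigma)=V_\mu$.
Otherwise $\cF(t\sigma)=0$.
\end{prop}
\pf We replace $\nu$ by a nearby rational vector, and put $A=A_{t\sigma}$.
In the proof of Lemma \ref{walls}, the coefficients $a_j(t\nu)$ are
non-decreasing in $t$. This is clear for the divisors $\partial_\delta$, and
follows for the orbit divisors from Lemma \ref{regular}, applied to a
multiple of $\nu-\bar\nu$. So $\fl N$ is the same as for $t=0$, where
$N=\cL_A(\bar\xi)\boxtimes\cO$. By Proposition \ref{hodge} (3),
\[
C_A(t\sigma)=(-q)^{\inv(t\sigma)}\,C(O_A,L).
\]

We claim that $\inv(t\sigma)=0$ is equivalent to (F1). It is clear that (F1)
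is sufficient. Conversely, let $\inv(t\sigma)=0$. Then $(\bar\xi,\delta)\geq0$
for all positive $\delta$. Let $\Psi$ be the set of roots orthogonal to
$\bar\xi$, and $v$ the projection of $\nu$ to its span. We have
$(\bar v,\delta)\leq0$ for the positive roots $\delta\in\Psi$, and $v$ is a
non-negative combination of these roots. So $|\bar v|^2=(\bar v,v)\leq0$.
Thus $\nu$ is orthogonal to $\delta+\theta_x\delta$ for $\delta\in\Psi$, and
$\Psi=\Phi_x$ by genericity. This proves the claim.

Assume (F1). Let $Q$ be as in the proof of Lemma \ref{walls}, and $M$ its
Levi subgroup containing $H$. The bundle $N$ is pulled back from $G/Q$. The
fiber $F$ of $O_A\to K/(K\cap Q)$ has dimension $d=\frac12|\Phi_x|$. We may
take the log resolution of $\overline{O_A}$ to be a homogeneous bundle over
$K/(K\cap Q)$. By the degeneration of the Hodge spectral sequence \cite{De},
the direct images of the sheaf in the term $r=0$ of \eqref{defC} are the
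bundles with fibers ${\rm Gr}_F^dH^{d+j}(F,L)$, tensored with the canonical
bundle of the base.

The identity component $K'$ of $K\cap[M,M]$ is a finite cover of $F$, on
which the local system becomes trivial. The cohomology of $K'$ has Hodge
types $(j,j)$, where $j$ is at most $d$ minus the number of positive roots
of $K'$ \cite{De}. So $\cF(t\sigma)=0$ unless $K'$ is a torus. Since $K'$
has the same rank as $\Phi_x$, this means that $\Phi_x$ is of type $A_1^d$.
In this case $F\simeq(\C^\times)^d$, and its cohomology vanishes unless the
local system is trivial, which by (R3) is the parity condition in (F2).

If (F2) holds, then the only nonzero direct image comes from the invariant
$d$-form on $F$, and its weight is $\bar\xi$. Moreover $K\cap Q$ is a Borel
subgroup of $K$, for which $\bar\xi$ is strictly dominant by (F1). So
$\cF(t\sigma)=\cD(e^\mu)$, where $\mu+\rho_c$ is dominant. This is $V_\mu$
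if $\mu$ is dominant, and $0$ otherwise. \qed

\subsection{The main theorem}
Fix $o\in E$ such that $0<\pr{o}{\alpha}<1$ for $\alpha\in\Phi^+$, and such
that $1$ and the numbers $\langle o,\alpha_i^\vee\rangle$ are linearly
independent over $\Q$. For a strictly dominant $\lambda\in P$ and
$\tau\in P$, put
\[
\sigma_{\lambda,\tau}=\bigl(x_0,\ \lambda+\tau+w_\tau\rho,\
\tau+w_\tau(\rho-o)\bigr).
\]
This is a generic state with position $\lambda+w_\tau o$, and its direction
is on no hyperplane of $\cA$. A path from $\sigma_{\lambda,\tau}$ is said
to be of {\it shape} $(\lambda,\tau)$.

\begin{prop}\label{start}
We have $\cF(\sigma_{\lambda,\tau})=\cD(e^{\lambda+\rho-2\rho_c}\hk_\tau)$.
\end{prop}
\pf The chamber $A_\sigma$ of $\sigma=\sigma_{\lambda,\tau}$ is the dominant
one, and $A_\nu=w_\tau A_\sigma$. We take for $\overline Z$ the
Bott-Samelson bundle over the closed orbit of $x_0$, which is the flag
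variety of $K$. The coefficient of $\partial_\gamma$ has integer part
$\pr{\tau+w_\tau\rho}{\gamma}-1$. So by \eqref{BS} and the formula for the
canonical bundle of a Bott-Samelson variety \cite{BK},
\[
\fl N=\bigl(\cL(\lambda)\boxtimes\cL(\tau^++\rho)\bigr)(-\Delta),\qquad
\omega_{\overline Z}(\Delta)=\cL(\rho-2\rho_c)\boxtimes\cL(-\rho).
\]
Thus $\cF(\sigma)$ is the Euler characteristic of
$\bigl(\cL(\lambda+\rho-2\rho_c)\boxtimes\cL(\tau^+)\bigr)(-\Delta)$. Each
$\mathbb{P}^1$-bundle in the tower, twisted by the ideal of its section,
acts on characters by $D_i-1$. This gives the formula. \qed

\begin{thm}\label{main}
Let $\lambda\in P$ be strictly dominant for $\Phi^+$, and let $\mu\in P$ be
dominant for $\Phi_c^+$. The multiplicity of $V_\mu$ in the discrete series
representation $\pi_\lambda$ is
\[
m_\lambda(\mu)=\sum_{\tau\in\Gamma}\#\{\,\text{\rm paths of shape
$(\lambda,\tau)$ and weight $\mu+2\rho_c$}\,\}.
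\]
Only the finitely many $\tau\in\Gamma$ with
$\tau\leq\mu+2\rho_c-\lambda-\rho$ in the dominance order can contribute.
\end{thm}
\pf By \eqref{blattner}, Theorem \ref{cauchy} and Proposition \ref{start},
we have $\pi_\lambda|_K=\sum_{\tau\in\Gamma}\cF(\sigma_{\lambda,\tau})$. Let
$\sigma$ be a generic state whose direction $\nu$ is in a region of $\cA$.
We claim that the multiplicity of $V_\mu$ in $\cF(\sigma)$ is the number of
paths from $\sigma$ of weight $\mu+2\rho_c$. We use induction on the number
of hyperplanes of $\cA$ meeting $\{\,t\nu\,|\,0<t<1\,\}$, which depends only
on the $W$-orbit of $\nu$. If it is zero, the claim is Proposition
\ref{end}. Otherwise we apply Proposition \ref{recursion} at the largest
$t<1$ for which $t\nu$ is on a hyperplane. Its terms correspond to the
possible ways to continue a path at that time, and the claim follows.

Finally, if $V_\mu$ occurs in $\cD(e^{\lambda+\rho-2\rho_c}\hk_\tau)$, then
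$\lambda+\rho-\rho_c+\tau\leq v(\mu+\rho_c)\leq\mu+\rho_c$ for some
$v\in W_K$. \qed

\begin{cor}
The $K$-type $V_\mu$ occurs in $\pi_\lambda$ if and only if there is a path
of shape $(\lambda,\tau)$ and weight $\mu+2\rho_c$ for some $\tau\in\Gamma$.
\end{cor}

\begin{ex}{\rm
(1) Let $G_\R=Sp(1,1)$ as in Example \ref{C2}, and let $\lambda=(a,b)$. We
have $2\rho_c=(2,2)$. For $\tau=(k,k)$ there is one path, which has no move
and gives $\mu=(a+k,b+k-1)$. For $\tau=(k,-k)$ with $k\geq1$, we have
$\xi=(a+k+2,b-k-1)$, and the only inversion is the compact root
$\gamma=(0,-2)$. The number $j=\pr{t\nu}{\gamma}$ decreases from a value
between $k$ and $k+1$, and the state is blocked if $j$ reaches $k+1-b>0$. A
path must therefore fold at an integer $j$ with $\max(1,k+2-b)\leq j\leq k$,
and this gives $\mu=(a+k,b-k-3+2j)$. So the $K$-types are
\[
(a+k,m)\quad\text{with}\quad k\geq0,\quad |b-1-k|\leq m\leq b-1+k,\quad
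m\equiv b-1+k\ ({\rm mod}\ 2),
\]
each with multiplicity one, in agreement with \cite{Di}.

(2) Let $G_\R=Sp(4,\R)$ as in Example \ref{C2}, and let $\lambda=(2,1)$ and
$\tau=(0,4)$. We have $2\rho_c=(1,1)$ and $\xi=(3,7)$. The only inversion is
the noncompact root $\gamma=(-1,1)$, and the state is blocked at
$\pr{t\nu}{\gamma}=4$. A fold there gives the weight $(7,3)$. There is also
one ascent, after which the position moves along the wall of $\gamma$. If no
other move is made, the weight is $(5,5)$. At $\pr{t\nu}{\gamma}=2$ there
are two descents, which give the weights $(4,6)$ and $(6,4)$. So this atom
contributes the $K$-types $(6,2)$, $(4,4)$, $(3,5)$ and $(5,3)$.}
\end{ex}

\begin{rem}{\rm
(1) The point $o$ serves only to order the hyperplanes of $\cA$ which are
met by a path. For a given $\tau$ it can be replaced by a nearby rational
point, so the paths can be listed by rational arithmetic. No
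Kazhdan-Lusztig-Vogan polynomial enters the rule.

(2) We used the regularity of $\lambda$ in Proposition \ref{start} and its
integrality in Lemma \ref{rankone}. Limits of discrete series and nonlinear
covering groups are not treated here.}
\end{rem}

\end{document}
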